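# The Aaronson–Ambainis inequality with the optimal variance exponent, and Max-$k$XOR of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polynomial $f:\{\pm1\}^n\to[-1,1]$ of degree $d$ has a variable of influence at least $\operatorname{Var}(f)^2/\operatorname{poly}(d)$. The exponent $2$ is optimal. It was previously known only with a loss exponential in $d$, and Turturean's recent proof of the Aaronson–Ambainis conjecture gives the exponent $5/2$.

Consequently, for odd $k$, every Max-$k$XOR instance of degree $D$ has an assignment satisfying a $\frac12+\frac1{\operatorname{poly}(k)\sqrt D}$ fraction of its constraints. The best known advantage was $e^{-O(k)}/\sqrt D$. We also show that the acceptance probability of a $q$-query quantum algorithm on a random input can be estimated classically, to root-mean-square error $\alpha$, with $\operatorname{poly}(q)/\alpha^2$ expected queries. The dependence on $\alpha$ is optimal.

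## 1. Introduction

Let $\Omega=\{\pm1\}^n$ carry the uniform measure. Write $x^S$ for $x$ with the coordinates in $S$ flipped, and $x^j=x^{\{j\}}$. The influence of coordinate $j$ is $\operatorname{Inf}_j(f)=\frac14\mathbb E(f(x)-f(x^j))^2$.

### 1.1 Previous results

A Max-$k$XOR instance consists of $m$ parity constraints on distinct $k$-sets of variables. It has degree $D$ if each variable occurs in at most $D$ constraints. Let $\operatorname{val}(x)$ be the fraction of constraints that $x$ satisfies. Barak et al. [BMO+] gave an efficient algorithm that finds an $x$ with
$$|\operatorname{val}(x)-\tfrac12|\ge e^{-O(k)}/\sqrt D .$$
Random instances show only that $O(\sqrt{k/D})$ cannot be exceeded. Even for the existence of a good assignment, this leaves a gap exponential in $k$.

The exponential loss comes from a theorem of Dinur, Friedgut, Kindler and O'Donnell on bounded polynomials. Aaronson and Ambainis [AA] conjectured that such polynomials have a variable of influence $\operatorname{poly}(\operatorname{Var}(f)/d)$, and Turturean proved this in November 2026. For $f:\Omega\to[-1,1]$ of degree at most $d$, the best bounds compare as follows.

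| Source | Lower bound on $\max_j\operatorname{Inf}_j(f)$ |
|---|---|
| [DFKO]; see also [OZ, DMP] | $\operatorname{Var}(f)^2/e^{O(d)}$ |
| [Tur]; see also [BDST, HMP] | $c\operatorname{Var}(f)^{5/2}/d^6$ |
| This paper | $c\operatorname{Var}(f)^2/d^{69}$ |

A bound $\operatorname{Var}(f)^2/\operatorname{poly}(d)$ was known for special classes, including completely bounded block-multilinear forms [BSW] and polynomials whose coefficients have constant magnitude on each level [Iva].

For constraint satisfaction the exact exponent is essential. Any exponent above $2$ gives an advantage that vanishes as the instance grows. For example, the exponent $5/2$ gives $\Omega(k^{-2}D^{-1/3}m^{-1/6})$.

### 1.2 New results

Throughout, $c,C>0$ are absolute constants.

**Theorem 1.** Every $f:\Omega\to[-1,1]$ of degree at most $d$, where $d\ge1$, satisfies
$$\max_j\operatorname{Inf}_j(f)\ \ge\ c\,\frac{\operatorname{Var}(f)^2}{d^{69}} .$$

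**Corollary 2.** Every Max-$k$XOR instance of degree $D$ has an assignment with
$$|\operatorname{val}(x)-\tfrac12|\ \ge\ \frac{c}{k^{35}\sqrt D}.$$
For odd $k$ the absolute value can be dropped.

**Theorem 3.** Let $f$ be as in Theorem 1 and let $\alpha,\gamma\in(0,1)$. There are decision trees with real outputs and the following guarantees on a uniformly random input.

1. One has mean-square error at most $\alpha^2$ and makes at most $Cd^{68}/\alpha^2$ queries in expectation.
2. One is within $\alpha$ of $f$ with probability at least $1-\gamma$ and makes at most $C(d+\log\frac1\alpha)^{63}\log(\frac2\gamma)/\alpha^2$ queries in expectation.

The acceptance probability of a $q$-query quantum algorithm is a bounded polynomial of degree at most $2q$ [BBCMW], so Theorem 3 applies to it. A strong simulation theorem for quantum algorithms also appears in [CKT]. The point of Theorem 3 is the dependence on $\alpha$, and I claim no novelty for the dependence on $\gamma$.

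The function $(x_1+\dots+x_n)/n$ has variance $1/n$ and influences $1/n^2$, so the exponent $2$ in Theorem 1 is optimal. Approximating it with mean-square error $1/(2n)$ takes $n/2$ expected queries, so the factor $\alpha^{-2}$ is optimal too.

The results have two limitations. The powers of $d$ are not optimized, and Turturean's bound remains stronger when the variance is large. Also, Corollary 2 is an existence theorem: unlike [BMO+], we do not give a polynomial-time algorithm for finding the assignment.

### 1.3 Method and credit

After some adaptive queries, every coordinate has small average weight in the fractional certificates of $f$. We show that $f$ is then sharply concentrated. There are three steps.

1. A large deviation witnessed by a distribution with small edge boundary can be traded for control of a small fixed set of coordinates (Sections 3 and 4). Such a set has little effect on average, because its certificate weight is small.
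2. For a polynomial of low degree, restricting attention to distributions with small boundary loses little (Sections 5 and 6).
3. The two estimates bound the optimal constant in the concentration inequality by half of itself plus $\operatorname{poly}(d)$ (Section 7).

The use of fractional certificates for this problem goes back to Lovett and Zhang [LZ]. The determinant in Section 3, the bound on its order of vanishing, and the summation over subcubes are taken from Turturean [Tur], who builds on Reimer [Rei]. Our routing lemma removes his hypothesis that certain faces be monochromatic, which lets us apply it to exponentially small sets.

The denoising operator is a smoothed version of that of Rudin, Osher and Fatemi [ROF]. Applying Markov's inequality to a noise parameter follows [FHKL, EI]. The last step adapts the hybrid argument of [OSSS].

## 2. Setup

A *certificate* for $f$ at $x$ is a vector $a^x\in[0,\infty)^n$ such that
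$$|f(x)-f(x^S)|\le a^x(S):=\sum_{j\in S}a_j^x\qquad\text{for all }S\subseteq[n].$$
Its *cost* is $\|a^x\|_1$. We use three known results.

* **Certificates** (Agarwal and Ben-David [ABD]; reproved in [Tur]). A function $f:\Omega\to[-1,1]$ of degree at most $d$ has a certificate of cost at most $\pi^2d^2$ at every point.
* **Markov's inequality.** A real polynomial $h$ of degree at most $d$ satisfies $|h'(0)|\le2d^2\max_{[0,1]}|h|$.
* **Bonami's inequality** [OD, Chapter 9]. A function $g$ of degree at most $d$ satisfies $\mathbb Eg^4\le9^d(\mathbb Eg^2)^2$.

A *density* is a function $Q\ge0$ on $\Omega$ with $\mathbb EQ=1$. Put
$$\mathbb E_QF=\mathbb E[QF],\qquad \operatorname{Ent}(Q)=\mathbb E[Q\log Q],\qquad \beta(Q)=\sum_j\mathbb E\,(Q(x)-Q(x^j))_+ .$$
We call $\beta(Q)$ the *boundary* of $Q$. For random variables, $\operatorname{Ent}$ denotes relative entropy with respect to the uniform law. We use its chain rule, data processing, and the Gibbs formula
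$$\tau\log\mathbb Ee^{F/\tau}=\max_Q\,[\mathbb E_QF-\tau\operatorname{Ent}(Q)],$$
where the maximum is attained at $Q\propto e^{F/\tau}$.

We write $A\lesssim B$ for $A\le CB$. Increasing $d$ if necessary, we assume that $d\ge d_0$ for a large absolute constant $d_0$. The implied constants in Sections 2–7 do not depend on $d_0$. Set
$$K=10d^2,\qquad \varepsilon=1/d .$$

**Theorem 4 (concentration).** Let $f:\Omega\to[-1,1]$ have degree at most $d$ and certificates $a^x$ of cost at most $K$. Suppose that $\eta>0$ and $\mathbb E_xa^x_j\le\eta$ for every $j$. Then:

1. $\tau\log\mathbb Ee^{\pm(f-\mathbb Ef)/\tau}\lesssim d^{61}(\eta/\tau)^{1-\varepsilon}$ for all $\tau>0$.
2. $\operatorname{Var}(f)\lesssim d^{66}\eta$.

Fix such an $f$ until the end of Section 7, and let $\varphi=f-\mathbb Ef$. For real $m\ge0$, let $\mathcal F_m$ be the family of functions
$$F(x)=\max_{S\subseteq W}\ \xi\,\varphi(x^S),\qquad \xi\in\{\pm1\},\quad |W|\le m .$$
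Thus $F$ is the value of $\pm\varphi$ when a coalition $W$ chooses its own bits. For such an $F$ and each $x$, fix a point $x^*=x^S$ attaining the maximum. Then for every $T\subseteq[n]$,
$$F(x^T)\ \ge\ \xi\,\varphi((x^*)^T)\ \ge\ F(x)-a^{x^*}(T).\tag{1}$$

For $\tau>0$ and $v\ge0$, define
$$Y_m(\tau,v)=\max_{F\in\mathcal F_m}\max_Q\,[\mathbb E_QF-\tau\operatorname{Ent}(Q)-v\beta(Q)],\qquad Z_m(\tau)=Y_m(\tau,0).$$
Both are nondecreasing in $m$, and $Z_m(\tau)=\max_{F\in\mathcal F_m}\tau\log\mathbb Ee^{F/\tau}$.

Each $F\in\mathcal F_m$ takes values in an interval of length $2$ containing $0$. Since $\xi\varphi(x)\le F(x)\le\xi\varphi(x)+a^x(W)$, we also have $0\le\mathbb EF\le\eta m$. Hoeffding's lemma therefore gives
$$0\le Y_m(\tau,v)\le Z_m(\tau)\le\min\Big\{2,\ \eta m+\frac1{2\tau}\Big\}.\tag{2}$$

Let $\Gamma\ge0$ be the least number such that
$$Z_m(\tau)\le2\eta m+\Gamma\,(\eta/\tau)^{1-\varepsilon}\qquad\text{for all }m\ge0,\ \tau>0.\tag{3}$$
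It is finite by (2). Our main task is to prove that $\Gamma\lesssim d^{61}$.

## 3. A routing lemma

Assign an arbitrary set $H_x\subseteq[n]$ to each $x\in\Omega$. Call a walk *admissible* if each step goes from the current point $x$ to some $x^S$ with $S\cap H_x=\emptyset$. Such a step has length $|S|$. Let $\ell(z,x)\in[0,\infty]$ be the least total length of an admissible walk from $z$ to $x$. Write $\partial A$ for the set of cube edges leaving $A$.

**Lemma 5.** For every $A\subseteq\Omega$ there are an injection $z\mapsto x(z)$ from $A$ to $\Omega$ and a permutation $z\mapsto z'$ of $A$ such that:

* $z'$ agrees with $-x(z)$ outside $H_{x(z)}$ for every $z\in A$;
* $\sum_{z\in A}\ell(z,x(z))\le|\partial A|$.

*Proof.* Assume $A\neq\emptyset$. Let $(e_x)_{x\in\Omega}$ be the standard basis and let $X_je_x=e_{x^j}$. For indeterminates $t_1,\dots,t_n$, put $U=\prod_j(X_j+t_j)$. Its entries are $U_{x,z}=\prod_{j:\,x_j=z_j}t_j$. We use the identity
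$$(X_j+t_j)(1-t_jX_j)=(1-t_j^2)X_j.\tag{4}$$

Let $k_j$ be the number of edges in direction $j$ inside $A$. These edges are disjoint. For each such edge $\{x,x^j\}$, subtract $t_j$ times column $x^j$ from column $x$ in the submatrix $U[A,A]$. By (4), the new column is divisible by $1-t_j^2$. So $(1-t_j^2)^{k_j}$ divides $\det U[A,A]$. These factors are coprime for different $j$, so their product divides the determinant.

Now set every $t_j=t$. The determinant is monic of degree $n|A|$, since only the diagonal entries have degree $n$. Hence its order of vanishing at $t=0$ is at most
$$n|A|-2\sum_jk_j=|\partial A| .$$

Define a matrix $B$ by
$$Be_x=\prod_{j\notin H_x}(1-tX_j)\,e_x .$$
By (4), $UBe_x$ is supported on points that agree with $-x$ outside $H_x$.

Since $B\equiv\mathrm{Id}\pmod t$, it has the inverse $\sum_{r\ge0}(\mathrm{Id}-B)^r$ over $\mathbb R[[t]]$. The entry $(B^{-1})_{x,z}$ is a sum of terms $\pm t^{\text{length}}$ over admissible walks from $z$ to $x$. It therefore has order at least $\ell(z,x)$.

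By the Cauchy–Binet formula,
$$\det U[A,A]=\sum_{|I|=|A|}\det\big((UB)[A,I]\big)\,\det\big(B^{-1}[I,A]\big).$$
Some summand has order at most $|\partial A|$. For that $I$, some term in the expansion of the second determinant has order at most $|\partial A|$. This term gives a bijection $z\mapsto x(z)$ from $A$ to $I$ with the required total length. Any nonzero term of the first determinant gives the bijection $x(z)\mapsto z'$ from $I$ to $A$. ∎

**Lemma 6.** For every density $Q$ there are jointly distributed random points $z,z',x,y$ such that:

1. $z$ and $z'$ both have density $Q$;
2. $z'$ agrees with $y$ outside $H_x$;
3. $\mathbb E\,\ell(z,x)\le\beta(Q)/2$;
4. $\operatorname{Ent}(x)+\operatorname{Ent}(y\mid x)\le\operatorname{Ent}(Q)$.

*Proof.* Let $A_s=\{Q>s\}$ for $s>0$. There are finitely many distinct such sets. For each of them and each subcube $\mathcal C$, apply Lemma 5 inside $\mathcal C$ to $A_s\cap\mathcal C$, with the sets $H_x$ restricted to the free coordinates.

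Choose a triple $(s,\mathcal C,z)$ with $z\in A_s\cap\mathcal C$ according to the measure $4^{-n}\,ds$. Each point lies in $2^n$ subcubes, so this is a probability measure and $z$ has density $Q$. Let $x=x(z)$ and $z'$ be given by Lemma 5, and let $y$ be the antipode of $x$ in $\mathcal C$. Statements 1 and 2 follow.

Each edge lies in $2^{n-1}$ subcubes, so
$$\mathbb E\,\ell(z,x)\le4^{-n}2^{n-1}\int_0^\infty|\partial A_s|\,ds=\beta(Q)/2 .$$

Let $I_s\subseteq\Omega^2$ be the set of pairs $(x,y)$ arising at level $s$. A pair determines $\mathcal C$, and then determines $z$ by injectivity. Hence $I_s$ has the same uniform measure as $A_s$, and $(x,y)$ has density $R=\int_0^\infty\mathbf 1_{I_s}\,ds$. Since the logarithm is increasing, we have pointwise
$$R\log R-R=\int_0^R\log s\,ds\le\int_0^\infty\mathbf 1_{I_s}\log s\,ds .$$
The right side has expectation $\mathbb E\int_0^Q\log s\,ds=\operatorname{Ent}(Q)-1$. Thus $\operatorname{Ent}(x,y)\le\operatorname{Ent}(Q)$, and the chain rule gives statement 4. ∎

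## 4. Trading entropy for a coalition

Fix $v,\delta>0$ and let $\psi(s)=\max\{-1,\min\{1,s/\delta\}\}$. For $F:\Omega\to\mathbb R$, define its *denoising* $G=\mathcal D_vF$ by the equation
$$F(x)=G(x)+v\sum_jJ_j(x),\quad\text{where }J_j(x)=\psi(\Delta_j(x)),\quad \Delta_j(x)=G(x)-G(x^j).\tag{5}$$
The parameter $\delta$ is auxiliary. From now on, $o(1)$ denotes a quantity that tends to $0$ as $\delta\to0$, with $n$ and all other parameters fixed.

**Lemma 7.** Equation (5) has a unique solution. The map $\mathcal D_v$ preserves pointwise order and means, and it commutes with the translations $x\mapsto x^S$. Moreover:

1. For every density $Q$, we have $\mathbb E_QF-\mathbb E_QG\le v\beta(Q)$.
2. If $Q\propto e^{\lambda G}$ with $\lambda>0$, then $\mathbb E_QF-\mathbb E_QG\ge\max\{0,\ v\beta(Q)-vn\lambda\delta\}$.

*Proof.* Let $\Psi$ be the even convex function with $\Psi'=\psi$ and $\Psi(0)=0$. A minimizer of
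$$\tfrac12\sum_x(F(x)-G(x))^2+v\sum_{\text{edges }\{x,y\}}\Psi(G(x)-G(y))$$
solves (5).

Suppose $F\le F'$, with solutions $G,G'$. At a maximum point of $G-G'$ we have $J_j\ge J_j'$ for every $j$. So $G-G'\le F-F'\le0$ at that point. This proves order preservation and uniqueness, and uniqueness gives commutation with translations.

Since $J_j(x^j)=-J_j(x)$, we have $\mathbb EG=\mathbb EF$ and
$$\mathbb E_QF-\mathbb E_QG=v\sum_j\mathbb E\big[(Q(x)-Q(x^j))_+J_j(x)\big].$$
This proves statement 1. If $Q\propto e^{\lambda G}$, every term is nonnegative. On an edge with $Q(x)>Q(x^j)$, either $J_j(x)=1$ or $Q(x)-Q(x^j)\le\lambda\delta Q(x)$. This proves statement 2. ∎

**Proposition 8.** For all $m\ge0$, all $\tau,v>0$ and all integers $r\ge1$,
$$Y_m(\tau,v)\le Z_{m+rK/v}(r\tau).$$

*Proof.* Put $L_m(\lambda)=\max_{F\in\mathcal F_m}\log\mathbb Ee^{\lambda\mathcal D_vF}$. We claim that for $\lambda\ge0$ and $\mu>0$,
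$$L_m(\lambda+\mu)\le L_{m+K/v}(\lambda)+\mu Z_m(1/\mu)+o(1).\tag{6}$$

Take $F\in\mathcal F_m$, $G=\mathcal D_vF$ and $Q\propto e^{(\lambda+\mu)G}$. Let $H_x=\{j:a^{x^*}_j>v\}$, so that $|H_x|\le K/v$. Apply Lemma 6.

By (1), an admissible step of length $|S|$ lowers $F$ by at most $v|S|$. With Lemma 7(2), this gives
$$\mathbb EF(x)\ge\mathbb E_QF-v\beta(Q)/2\ge\mathbb E_QG-o(1).\tag{7}$$

For a set $H$, write $F^H(y)=\max_{S\subseteq H}F(y^S)$. Then $F^H\in\mathcal F_{m+|H|}$. For each $S\subseteq H$, the function $F^H$ dominates the translate $y\mapsto F(y^S)$. Since $\mathcal D_v$ preserves order and commutes with translations,
$$(\mathcal D_vF^H)(y)\ge G(y^S)\qquad\text{for all }y\text{ and all }S\subseteq H.$$
As $z'$ agrees with $y$ outside $H_x$, it follows that
$$\mathbb E\,(\mathcal D_vF^{H_x})(y)\ge\mathbb EG(z')=\mathbb E_QG.\tag{8}$$

Apply the Gibbs formula to $x$ in (7), and to $y$ conditionally on $x$ in (8):
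$$\mu\,\mathbb E_QG\le\mu Z_m(1/\mu)+\operatorname{Ent}(x)+o(1),\qquad \lambda\,\mathbb E_QG\le L_{m+K/v}(\lambda)+\operatorname{Ent}(y\mid x).$$
Add these inequalities and use Lemma 6(4). Since $\log\mathbb Ee^{(\lambda+\mu)G}=(\lambda+\mu)\mathbb E_QG-\operatorname{Ent}(Q)$, we obtain (6).

Now apply (6) $r$ times with $\mu=1/(r\tau)$. Since $L_{m'}(0)=0$ for every $m'$,
$$\tau L_m(1/\tau)\le Z_{m+rK/v}(r\tau)+o(1).$$
Lemma 7(1) gives $Y_m(\tau,v)\le\tau L_m(1/\tau)$. Let $\delta\to0$. ∎

## 5. Using the degree

The next lemma turns a large gradient into a large deviation while keeping control of the boundary. For a density $Q$ and a map $b:\Omega\to[0,1]^n$, put
$$\underline Q_l(x)=\min\{Q(x),Q(x^l)\},\qquad \beta(Q,b)=\sum_l\mathbb E\Big[\underline Q_l(x)\min\{1,\|b(x)-b(x^l)\|_1\}\Big].$$

**Lemma 9.** Let $F\in\mathcal F_m$, $s>0$ and $w\ge0$. Then
$$\mathbb E_Q\sum_jb_j(x)\big(F(x)-F(x^j)\big)\le8d^2M,$$
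where
$$M=Y_m(s,w)+s\big(\operatorname{Ent}(Q)+\mathbb E_Q\|b\|_1\big)+w\big(\beta(Q)+\beta(Q,b)\big).$$

*Proof.* By symmetry, assume that $F(x)=\max_{S\subseteq W}\varphi(x^S)$. Fix $p\in[0,1]$ and make three random choices.

* Draw $x$ with density $Q$.
* Draw $R\subseteq[n]$ by including each $j$ independently with probability $(1+b_j(x))/2$. Call this conditional law $\pi_x$.
* Draw $V\subseteq R$ by keeping each element independently with probability $p$.

Let $Q_p$ be the density of $x^V$.

The pair $(x,R)$ has relative entropy at most $\operatorname{Ent}(Q)+\mathbb E_Q\|b\|_1$. The channel $(x,R)\mapsto x^V$ sends the uniform law to the uniform law. Hence
$$\operatorname{Ent}(Q_p)\le\operatorname{Ent}(Q)+\mathbb E_Q\|b\|_1.$$

For fixed $R$ the channel is an average of translations. By convexity and the triangle inequality,
$$\beta(Q_p)\le\sum_l\mathbb E\sum_R\big(Q(x)\pi_x(R)-Q(x^l)\pi_{x^l}(R)\big)_+ .$$
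The inner sum is at most $(Q(x)-Q(x^l))_++\underline Q_l(x)\,d_{\rm TV}(\pi_x,\pi_{x^l})$. Therefore $\beta(Q_p)\le\beta(Q)+\beta(Q,b)$.

Let $h_b(p)=\mathbb E\,\varphi((x^*)^V)$. This is a polynomial in $p$ of degree at most $d$. The points $(x^*)^V$ and $x^V$ agree outside $W$. So each of $\pm h_b(p)$ is at most $\mathbb E_{Q_p}F'$ for some $F'\in\mathcal F_m$. By the definition of $Y_m$, we get $|h_b|\le M$ on $[0,1]$. The same bound holds for $h_0$, the polynomial obtained with $b\equiv0$.

Markov's inequality now gives
$$\tfrac12\,\mathbb E_Q\sum_jb_j(x)\big(\varphi(x^*)-\varphi((x^*)^j)\big)=h_0'(0)-h_b'(0)\le4d^2M .$$
Finally, $F(x)-F(x^j)\le\varphi(x^*)-\varphi((x^*)^j)$ by (1). ∎

## 6. The boundary penalty costs little

We will apply Lemma 9 with $b$ built from the gradient of a denoised function. To bound $\beta(Q,b)$ we need a second-order estimate, which comes from differencing (5).

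**Lemma 10.** Let $G=\mathcal D_vF$ and $Q\propto e^{G/\tau}$. Let $\chi:\mathbb R\to[0,1]$ be nondecreasing and zero on $(-\infty,0]$. Put
$$b_j(x)=\chi(\Delta_j(x)),\qquad c_{jl}(x)=J_l(x)-J_l(x^j).$$
Then
$$\begin{aligned}\mathbb E_Q\sum_jb_j(x)\big(F(x)-F(x^j)\big)\ \ge\ &\mathbb E_Q\sum_jb_j\,(\Delta_j+2vJ_j)\\&+\frac v2\sum_{j\ne l}\mathbb E\Big[\underline Q_l(x)\,|c_{jl}(x)|\,|b_j(x)-b_j(x^l)|\Big]-\frac{2vn^2\delta}{\tau}.\end{aligned}$$
The first two terms on the right are nonnegative.

*Proof.* Subtracting (5) at $x^j$ from (5) at $x$ gives
$$F(x)-F(x^j)=\Delta_j(x)+2vJ_j(x)+v\sum_{l\ne j}c_{jl}(x).$$
Fix $l\neq j$. Since $c_{jl}(x^l)=-c_{jl}(x)$,
$$\mathbb E[Q\,b_j\,c_{jl}]=\mathbb E\Big[(c_{jl}(x))_+\big(Q(x)b_j(x)-Q(x^l)b_j(x^l)\big)\Big].$$

Suppose that $c_{jl}(x)>0$. Then
$$\Delta_j(x)-\Delta_j(x^l)=\Delta_l(x)-\Delta_l(x^j)>0,$$
so $b_j(x)\ge b_j(x^l)$. Also $J_l(x)>-1$, so $\Delta_l(x)>-\delta$ and $Q(x)\ge e^{-\delta/\tau}Q(x^l)$. Together these give
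$$Q(x)b_j(x)-Q(x^l)b_j(x^l)\ge\underline Q_l(x)\,|b_j(x)-b_j(x^l)|-\frac\delta\tau Q(x^l).$$
Multiply by $(c_{jl})_+\le2$ and take expectations. By the symmetry $x\leftrightarrow x^l$, we may replace $(c_{jl})_+$ by $|c_{jl}|/2$ in the main term. Summing over $j\ne l$ proves the inequality. Nonnegativity holds because $b_j>0$ implies $\Delta_j>0$. ∎

**Proposition 11.** If $0<u\le\tau/d^8$, then
$$Z_m(\tau)-Y_m(\tau,u)\ \lesssim\ d^{10}\sqrt{u/\tau}\;\eta m+\Big(d^{61}+\frac\Gamma d\Big)(\eta/\tau)^{1-\varepsilon}.$$

*Proof.* Put $\rho=d^8$, and note that $\rho^{2\varepsilon}=d^{16/d}\lesssim1$. Let
$$\omega(s)=(\eta/s)^{1-\varepsilon},\qquad \zeta(s)=2\eta m+\Gamma\omega(s).$$
By (3), $Z_m\le\zeta$. The function $\zeta$ is nonincreasing, and $\zeta(s/k)\le k\zeta(s)$ for $k\ge1$.

Fix $F\in\mathcal F_m$ attaining $Z_m(\tau)$, and let
$$P(v)=\max_Q[\mathbb E_QF-\tau\operatorname{Ent}(Q)-v\beta(Q)].$$
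Then $P(0)=Z_m(\tau)$ and $P(u)\le Y_m(\tau,u)$. The function $P$ is continuous, because $0\le\beta\le n$.

Fix $0<v\le u$. Let $G=\mathcal D_vF$ and $Q\propto e^{G/\tau}$. By Lemma 7,
$$0\le P(v)\le\tau\log\mathbb Ee^{G/\tau}=\mathbb E_QG-\tau\operatorname{Ent}(Q)\le\mathbb E_QF-\tau\operatorname{Ent}(Q).$$
Using $Q$ as a candidate for $P(2v)$, we obtain
$$P(v)-P(2v)\le2v\beta(Q).\tag{9}$$
The same chain gives $\tau\operatorname{Ent}(Q)\le\mathbb E_QF\le Z_m(\tau/2)+\frac\tau2\operatorname{Ent}(Q)$, and so
$$\operatorname{Ent}(Q)\lesssim\zeta(\tau)/\tau.\tag{10}$$
It remains to bound $\beta(Q)$.

*Step 1: counting steep edges.* Let $N_s=\mathbb E_Q\#\{j:\Delta_j>s\}$ for $\delta/2\le s\le\tau$. Take $\chi=\mathbf 1_{(s,\infty)}$ in Lemma 10. When $\Delta_j>s$ we have $\Delta_j+2vJ_j\ge s+v$. Apply Lemma 9 with $w=0$ and entropy parameter $s'=(s+v)/(16d^2)$. This gives
$$(s+v)N_s\le8d^2Z_m(s')+\tfrac12(s+v)\big(\operatorname{Ent}(Q)+N_s\big)+o(1).$$
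Rearranging and using (10), we get, uniformly in $s$,
$$N_s\lesssim d^4\,\frac{\zeta(s+v)}{s+v}+o(1).\tag{11}$$

*Step 2: a test field with small boundary.* Let $h=\rho v\le\tau$. Now take
$$b_j=\min\{1,(\Delta_j)_+/h\},\qquad X=\mathbb E_Q\sum_jb_j(x)\big(F(x)-F(x^j)\big).$$
For each $x$ and $j$, either $J_j=1$ or $b_j\le\delta/h$. So the first term in Lemma 10 gives $2v\,\mathbb E_Q\|b\|_1\le X+o(1)$. Also $\beta(Q)=\mathbb E_Q\sum_j(1-e^{-\Delta_j/\tau})_+$. Hence
$$\beta(Q)\le\mathbb E_Q\|b\|_1\le\frac X{2v}+o(1).\tag{12}$$

We claim that
$$\beta(Q,b)\le2N_{\delta/2}+\frac{4X}v+o(1).\tag{13}$$
Pairs $(x,l)$ with $|\Delta_l(x)|>\delta/2$ contribute at most $2N_{\delta/2}$ to $\beta(Q,b)$. For the other pairs, we bound $\|b(x)-b(x^l)\|_1$ one coordinate $j$ at a time.

* If $j=l$ or $|\Delta_l(x^j)|<\delta$, then $|\Delta_j(x)-\Delta_j(x^l)|\le2\delta$. Thus $|b_j(x)-b_j(x^l)|\le2\delta/h$, and these terms contribute $o(1)$ in total.
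* Otherwise $j\ne l$, $|J_l(x^j)|=1$ and $|J_l(x)|\le\frac12$, so $|c_{jl}(x)|\ge\frac12$. By the second term in Lemma 10, these terms contribute at most $4X/v+o(1)$.

This proves (13).

*Step 3: applying the coalition bound.* Apply Lemma 9 with $s=w=v/\rho^2$. By (12) and (13),
$$X\le8d^2\Big[Y_m(w,w)+w\big(\operatorname{Ent}(Q)+2N_{\delta/2}+5X/v\big)\Big]+o(1).$$
The coefficient of $X$ on the right is $40d^2/\rho^2\le\frac12$. So (10) and (11) give
$$X\lesssim d^2\,Y_m(w,w)+d^6\zeta(v)/\rho^2+o(1).$$

Proposition 8 with $r=\rho^4$ gives $Y_m(w,w)\le Z_{m+K\rho^6/v}(\rho^2v)$. We also have $Y_m(w,w)\le2$. Using (3) and $\min\{1,\eta/v\}\le\omega(v)$, we get
$$Y_m(w,w)\lesssim\eta m+K\rho^6\omega(v)+\Gamma\omega(v)/\rho^2 .$$
Therefore
$$X\lesssim d^2\eta m+\big(d^4\rho^6+d^6\Gamma/\rho^2\big)\,\omega(v)+o(1).\tag{14}$$

*Step 4: summing over scales.* We have
$$\tau\beta(Q)\le\mathbb E_Q\sum_j\min\{\tau,(\Delta_j)_+\}=h\,\mathbb E_Q\|b\|_1+\int_h^\tau N_s\,ds .$$
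By (12), the first term is at most $\rho X/2+o(1)$. By (11),
$$\int_h^\tau N_s\,ds\lesssim d^4\eta m\log(\tau/v)+d^4\Gamma\omega(v)/\rho+o(1).$$
Insert (14) and $\rho=d^8$, use (9), and let $\delta\to0$. The result is
$$P(v)-P(2v)\lesssim d^{10}\sqrt{v/\tau}\;\eta m+\Big(d^{60}+\frac\Gamma{d^2}\Big)(v/\tau)^{\varepsilon}\,\omega(\tau).$$
Sum this over $v=2^{-i}u$ for $i\ge1$. Since $\sum_{i\ge1}2^{-i\varepsilon}\lesssim d$, the proposition follows. ∎

## 7. Proof of Theorem 4

**Part 1.** Fix $m\ge0$ and $\tau\ge\eta$. For $k\ge0$ define
$$\tau_k=2^k\tau,\qquad u_k=2^{k/2}d^{-22}\tau,\qquad m_0=m,\qquad m_{k+1}=m_k+2K/u_k .$$
Every $m_k$ is at most $m'=m+70d^{24}/\tau$. Combine Proposition 11 with the case $r=2$ of Proposition 8:
$$Z_{m_k}(\tau_k)-Z_{m_{k+1}}(\tau_{k+1})\lesssim\frac{2^{-k/4}}d\,\eta m'+2^{-k/2}\Big(d^{61}+\frac\Gamma d\Big)(\eta/\tau)^{1-\varepsilon}.$$
By (2), $\limsup_kZ_{m_k}(\tau_k)\le\eta m'$. Summing over $k$ gives, for an absolute constant $C_1$,
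$$Z_m(\tau)\le\Big(1+\frac{C_1}d\Big)\eta m'+C_1\Big(d^{61}+\frac\Gamma d\Big)(\eta/\tau)^{1-\varepsilon}.$$

Take $d_0\ge2C_1$. Since $\eta/\tau\le(\eta/\tau)^{1-\varepsilon}$, there is an absolute constant $C_2\ge2$ such that
$$Z_m(\tau)\le2\eta m+\Big(C_2d^{61}+\frac\Gamma2\Big)(\eta/\tau)^{1-\varepsilon}.$$
This also holds for $\tau<\eta$, because $Z_m\le2$. By the minimality of $\Gamma$ in (3), we have $\Gamma\le C_2d^{61}+\Gamma/2$. As $\Gamma$ is finite, $\Gamma\le2C_2d^{61}$. Part 1 is the case $m=0$ of (3).

**Part 2.** Let $g_j(x)=f(x)-f(x^j)$, and for $\theta>0$ let
$$S(\theta)=\mathbb E\sum_jg_j\,\mathbf 1[g_j>\theta].$$
Apply Lemma 9 with $F=\varphi$, $Q\equiv1$, $b_j=\mathbf 1[g_j>\theta]$, $w=0$ and $s=\theta/(16d^2)$. Since $\theta\,\mathbb E\|b\|_1\le S(\theta)$, we get $S(\theta)\le8d^2Z_0(s)+S(\theta)/2$. By Part 1,
$$S(\theta)\lesssim d^{65}(\eta/\theta)^{1-\varepsilon}.$$

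Let $\Theta=2\cdot9^d\eta$. Because $\varepsilon=1/d$, we have $(\Theta/\eta)^\varepsilon\le18$. Each $g_j$ has a symmetric distribution, so
$$\tfrac12\sum_j\mathbb E\,g_j^2\,\mathbf 1[|g_j|\le\Theta]\le\int_0^\Theta S(\theta)\,d\theta\lesssim d^{66}\eta.\tag{15}$$

It remains to remove the truncation. We have $\mathbb E|g_j|\le\mathbb Ea_j^x\le\eta$. Hölder's inequality gives $(\mathbb Eg_j^2)^3\le(\mathbb E|g_j|)^2\,\mathbb Eg_j^4$. With Bonami's inequality, this yields $\mathbb Eg_j^2\le9^d\eta^2$. Hence
$$\mathbb E\,g_j^2\,\mathbf 1[|g_j|>\Theta]\le\frac{\mathbb Eg_j^4}{\Theta^2}\le\frac{9^d(\mathbb Eg_j^2)^2}{\Theta^2}\le\tfrac14\mathbb Eg_j^2 .$$
So the left side of (15) is at least $\frac38\sum_j\mathbb Eg_j^2=\frac32\sum_j\operatorname{Inf}_j(f)\ge\operatorname{Var}(f)$. ∎

## 8. Proofs of the main results

### Proof of Theorem 3

Fix certificates $a^x$ of cost at most $K$, and a threshold $\eta>0$. Consider the following decision tree. While some unqueried coordinate $j$ has
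$$\mathbb E[a_j^x\mid\text{answers so far}]>\eta,$$
query the first such coordinate. When there is none, output the conditional mean of $f$.

Summing over the nodes that query $j$ gives $\eta\Pr[j\text{ is queried}]\le\mathbb Ea_j^x$. So the expected number of queries is at most $K/\eta$. At every leaf, the restriction of $f$, with the restricted certificates, satisfies the hypotheses of Theorem 4.

For Part 1, take $\eta=c\alpha^2/d^{66}$ and apply Theorem 4(2) at each leaf.

For Part 2, first increase $d$ so that $d\ge\log(1/\alpha)$. Let $\Gamma_0=2C_2d^{61}$ and set
$$\tau=\frac{\alpha}{2\log(2/\gamma)},\qquad \eta=\tau\Big(\frac\alpha{2\Gamma_0}\Big)^{1/(1-\varepsilon)}.$$
By Theorem 4(1), at every leaf the error exceeds $\alpha$ with probability at most $2e^{-\alpha/(2\tau)}=\gamma$. Since $(2\Gamma_0/\alpha)^{1/(d-1)}\lesssim1$, we have $K/\eta\lesssim d^{63}\log(2/\gamma)/\alpha^2$. ∎

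### Proof of Theorem 1

Let $\sigma^2=\operatorname{Var}(f)>0$, $\varphi=f-\mathbb Ef$ and $I=\max_j\operatorname{Inf}_j(f)$. Take the tree of Theorem 3(1) with $\alpha=\sigma/2$. Let $E_j$ be the event that it queries $j$, and let $p_j=\Pr[E_j]$. Then $\sum_jp_j\lesssim d^{68}/\sigma^2$.

Let $x,y$ be independent and uniform, and run the tree on $x$. Form a hybrid point by replacing each queried coordinate of $x$, in query order, by the corresponding coordinate of $y$. Let $u^{(j)}$ be the hybrid just before coordinate $j$ is replaced, and let $u$ be the final hybrid. Conditionally on reaching any given node, the current hybrid is uniform.

In particular, $u$ is uniform and independent of the leaf. So
$$\mathbb E[\varphi(x)\varphi(u)]=\mathbb E\big[(\varphi(x)-\mathbb E[\varphi\mid\text{leaf}])\,\varphi(u)\big]\le\sigma^2/2 .$$

Let $\partial_jf$ be the partial derivative of the multilinear polynomial $f$. Telescoping gives
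$$\varphi(x)-\varphi(u)=\sum_j\mathbf 1_{E_j}\,(x_j-y_j)\,\partial_jf(u^{(j)}).$$
The factor $\mathbf 1_{E_j}\partial_jf(u^{(j)})$ depends on neither $x_j$ nor $y_j$, and its second moment is $p_j\operatorname{Inf}_j(f)$. Multiply the identity by $\varphi(x)$, average the $j$th term over $x_j$ and $y_j$, and apply Cauchy–Schwarz:
$$\frac{\sigma^2}2\le\sum_j\mathbb E\big[\mathbf 1_{E_j}\,\partial_jf(x)\,\partial_jf(u^{(j)})\big]\le\sum_j\sqrt{p_j}\,\operatorname{Inf}_j(f).$$
Since $f$ has degree at most $d$, we have $\sum_j\operatorname{Inf}_j(f)\le d\sigma^2$. A second application of Cauchy–Schwarz gives
$$\frac{\sigma^4}4\le\Big(\sum_j\operatorname{Inf}_j(f)\Big)\Big(I\sum_jp_j\Big)\lesssim d\sigma^2\cdot I\cdot\frac{d^{68}}{\sigma^2}=d^{69}I .\qquad∎$$

### Proof of Corollary 2

For an instance with $m$ constraints, write $\operatorname{val}(x)=\frac12+\frac{P(x)}{2m}$. Here $P$ is a sum of $m$ distinct monomials of degree $k$ with coefficients $\pm1$. Thus $\operatorname{Var}(P)=m$ and $\operatorname{Inf}_j(P)\le D$.

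Let $M=\max_x|P(x)|$. Theorem 1 applied to $P/M$ gives
$$\frac D{M^2}\ge\frac{c\,m^2}{k^{69}M^4},\qquad\text{so}\qquad\frac Mm\ge\frac{\sqrt c}{k^{35}\sqrt D}.$$
For odd $k$ we have $P(-x)=-P(x)$, so the value $+M$ is attained. ∎

## References

[AA] S. Aaronson and A. Ambainis. The need for structure in quantum speedups. *Theory of Computing* 10 (2014), 133–166.

[ABD] A. Agarwal and S. Ben-David. Oracle separations for the quantum-classical polynomial hierarchy. The certificate bound is used in the form stated and proved in [Tur].

[BBCMW] R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM* 48 (2001).

[BDST] G. Blanc, J. Docter, C. Strassle and L.-Y. Tan. Proof of the Aaronson–Ambainis conjecture: an exposition. arXiv:2611.11626.

[BMO+] B. Barak, A. Moitra, R. O'Donnell, P. Raghavendra, O. Regev, D. Steurer, L. Trevisan, A. Vijayaraghavan, D. Witmer and J. Wright. Beating the random assignment on constraint satisfaction problems of bounded degree. arXiv:1505.03424.

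[BSW] N. Bansal, M. Sinha and R. de Wolf. Influence in completely bounded block-multilinear forms and classical simulation of quantum algorithms. *CCC* 2022.

[CKT] A. Cakan, D. Khurana and K. Tomer. Impossibility of PKE from quantum random oracles via a strong Aaronson–Ambainis simulation theorem. arXiv:2612.06198.

[DFKO] I. Dinur, E. Friedgut, G. Kindler and R. O'Donnell. On the Fourier tails of bounded functions over the discrete cube. *Israel J. Math.* 160 (2007), 389–412.

[DMP] A. Defant, M. Mastyło and A. Pérez. On the Fourier spectrum of functions on Boolean cubes. *Math. Ann.* 374 (2019).

[EI] A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the Hamming cube. *Probab. Theory Related Fields* 178 (2020).

[FHKL] Y. Filmus, H. Hatami, N. Keller and N. Lifshitz. On the sum of the $L_1$ influences of bounded functions. *Israel J. Math.* 214 (2016).

[HMP] T. Huffstutler, D. Miloschewsky and S. Podder. A short proof of the Aaronson–Ambainis conjecture via the completion framework. arXiv:2611.12795.

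[Iva] P. Ivanisvili. Polynomial growth of Bohnenblust–Hille constants on the Hamming cube. arXiv:2609.12427.

[LZ] S. Lovett and J. Zhang. Fractional certificates for bounded functions. *ITCS* 2023.

[OD] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[OSSS] R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree has an influential variable. *FOCS* 2005.

[OZ] R. O'Donnell and Y. Zhao. Polynomial bounds for decoupling, with applications. *CCC* 2016.

[Rei] D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.* 9 (2000).

[ROF] L. Rudin, S. Osher and E. Fatemi. Nonlinear total variation based noise removal algorithms. *Physica D* 60 (1992).

[Tur] D. Turturean. A proof of the Aaronson–Ambainis conjecture. arXiv:2611.09773.
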